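\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath}

\title{$\mathbb{Q}$-Fano varieties with large volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14J45; Secondary 14E30, 32M25}
\keywords{Fano variety, terminal singularity, volume, foliation.}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sV}{\mathcal{V}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}

\theoremstyle{definition}
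\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem*{nott}{Notation and terminology}

\begin{document}

\begin{abstract}
We prove that a $\Q$-factorial terminal Fano variety of dimension $n$, Picard number one and index $a$ has anti-canonical volume at most $(100a)^{2\varphi^n}$, where $\varphi$ is the golden ratio. If canonical singularities are allowed, or if the index is not fixed, then the logarithm of the volume can be of order $2^n$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro_section}

Our aim is to bound the anti-canonical volumes of the Fano varieties produced by the minimal model program, in terms of their dimension and index. A \emph{log Fano variety} is a projective variety $X$ with log-terminal singularities and with $-K_X$ ample. Its \emph{index} is the least positive integer $a$ for which $aK_X$ is Cartier. If moreover $X$ is terminal, $\Q$-factorial and of Picard number one, then $X$ is a \emph{$\Q$-Fano variety}.

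We first review what is known for log Fano varieties. A log del Pezzo surface of index $a\geq 2$ has volume at most $2(a+1)^2/a$ by \cite{jiang}, and Fujita \cite{fujita} classified those of volume at least $2a$. In any dimension $n$, the volume is bounded in terms of $n$ and $a$, as Batyrev conjectured; see \cite{HMX, birkar}. Recently, Bie, Du and Yu \cite{BDY} obtained the bound $C_na^{2^n-n-1}$, where the exponent of $a$ is optimal and the constant $C_n$ is not explicit. The dependence on $n$ is expected to be governed by Sylvester's sequence $s_0=2$, $s_k=s_0\cdots s_{k-1}+1$, which satisfies $s_k>2^{2^{k-1}}$. Nill \cite{nill} conjectured that the largest volume for $a=1$ and $n\geq 3$ is $2(s_{n-1}-1)^2$, a value attained by a weighted projective space. This is known for threefolds \cite{prokhorov}, for toric varieties \cite{BKN}, and for $\Q$-factorial fourfolds of Picard number one \cite{BY}.

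We turn to terminal singularities. Kasprzyk \cite{kasprzyk} found terminal weighted projective spaces of volume greater than $s_{n-1}^2$. Thus neither the Gorenstein condition nor the terminal condition, taken alone, keeps the logarithm of the volume below the order $2^n$. The two conditions together seem to be much stronger. Extending the computations in \cite{kasprzyk}, Wang \cite{wang} constructed Gorenstein terminal weighted projective spaces of odd dimension which were conjectured there to have the largest volume, and the logarithms of their volumes are only of order $2^{n/2}$. Bie and Yu \cite{BY} proved the sharp bound $648$ for Gorenstein $\Q$-Fano fourfolds.

In this paper, we prove that the order of growth does drop, for every fixed index and without any toric assumption. Set $\varphi:=(1+\sqrt{5})/2=1.618\ldots$.

\begin{thm}\label{mainthm}
Let $a$ be a positive integer, and let $X$ be an $n$-dimensional variety of one of the following kinds:
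\begin{enumerate}
\item a $\Q$-Fano variety such that $aK_X$ is Cartier,
\item a general fiber of a Mori fiber space $Y\to T$ such that $aK_Y$ is Cartier.
\end{enumerate}
Then we have
\[
\bigl((-aK_X)^n\bigr)\leq(100a)^{2\varphi^n}.
\]
\end{thm}

In the second case, $X$ need not have Picard number one. Theorem \ref{mainthm} has the following consequences.

\begin{corollary}\label{maincor}
\begin{enumerate}
\item\label{maincor1}
A $\Q$-factorial Gorenstein log Fano variety of dimension $n$ and Picard number one whose volume exceeds $10^{4\varphi^n}$ has a crepant exceptional divisor. For $n\geq 15$, this threshold is smaller than $2(s_{n-1}-1)^2$.
\item\label{maincor2}
Let $X$ be an $n$-dimensional $\Q$-Fano variety of index $a$. If $-K_X\equiv qA$ for a Weil divisor $A$ and $q>0$, then $aq\leq(100a)^{2\varphi^n}$.
\item\label{maincor3}
Let $Y\to T$ be a Mori fiber space of relative dimension $n$ such that $aK_Y$ is Cartier. Then the multiplicities of the components of the fiber over a point of codimension one add up to at most $(100a)^{2\varphi^n}$.
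\end{enumerate}
\end{corollary}

We do not claim that $\varphi$ is optimal. The examples in \cite{wang} suggest that the true base is $\sqrt{2}$, and our method does not reach it. We also do not settle Nill's conjecture.

Our starting point is the method of \cite{BY}. The terms of the Harder--Narasimhan filtration of $T_X$ are foliations with algebraic leaves. Principal parts bound degrees by slopes, as in \cite{RC, LZ, BY}. Conversely, the integrality of degrees on a leaf bounds the remaining slopes from below, as in \cite{JLL, BY}. These two estimates allow the degree of a leaf to be squared whenever its dimension goes up by one, which gives the order $2^n$.

The new point is Proposition \ref{keyprop}: if $X$ is terminal, then the normal determinant of such a foliation has degree at least $1/a$ on every prime divisor of a general leaf outside the exceptional locus. It replaces squaring by a multiplicative Fibonacci recursion. To apply it, we need divisors of small degree on the leaves. When the filtration provides none, we produce them from rational curves in a space of smaller leaves (see Section \ref{degree_section}).

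\begin{nott}
We work over an algebraically closed field of characteristic zero, which we may take to be $\C$. We follow \cite{KoMo} for singularities. A \emph{Mori fiber space} is a surjective morphism $Y\to T$ with connected fibers between normal projective varieties such that $Y$ is $\Q$-factorial and terminal, $\dim T<\dim Y$, $\rho(Y/T)=1$, and $-K_Y$ is ample over $T$. We often use the same letter for a $\Q$-Cartier divisor and for its pullbacks. Logarithms are natural logarithms.

A \emph{foliation} on a normal variety $X$ is a saturated subsheaf $\sF\subset T_X$ closed under the Lie bracket. Its canonical class is $K_\sF:=-c_1(\sF)$. We say that $\sF$ is \emph{algebraic} if its general leaf is open in its Zariski closure.
\end{nott}

\section{Foliations}\label{fol_section}

This section collects the known results that we need. Let $X$ be a normal projective variety of dimension $n\geq 2$, and let $H$ be an ample Cartier divisor on $X$.

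\begin{definition}\label{slopedfn}
The \emph{slope} of a nonzero torsion-free sheaf $\sE$ is
\[
\frac{(c_1(\sE)\cdot H^{n-1})}{(H^n)\rank\sE}.
\]
Let $\mu_1\geq\dots\geq\mu_n$ be the slopes of the Harder--Narasimhan quotients of $T_X$, each repeated according to its rank. An integer $0\leq j\leq n$ is a \emph{break} if $j\in\{0,n\}$ or $\mu_j>\mu_{j+1}$. For a break $j$, let $\sF_j$ be the term of rank $j$ of the filtration, and set
\[
t_j:=\mu_{j+1}+\dots+\mu_n.
\]
\end{definition}

By a \emph{general curve} we mean a general complete intersection $C$ of $n-1$ members of $|mH|$, where $m$ is sufficiently large and divisible. It avoids any prescribed closed subset of codimension two. By the Mehta--Ramanathan theorem, the bundles $\sF_j|_C$ form the Harder--Narasimhan filtration of $T_X|_C$, and the usual slopes of this filtration are the numbers $\mu_l(H\cdot C)$. Recall also that tensor products and symmetric powers of semistable bundles on $C$ are semistable, and that a bundle on $C$ is ample if and only if all of its Harder--Narasimhan slopes are positive.

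\begin{thm}[{\cite[Theorem 0.1]{BM}}]\label{BMthm}
Let $\sG$ be a foliation of rank $r$ on a nonsingular projective variety $B$. Let $f\colon C\to B$ be a nonconstant morphism from a nonsingular projective curve. Assume that $\sG$ is a subbundle of $T_B$ near $f(C)$ and that $f^*\sG$ is ample. Take $b\in f(C)$.
\begin{enumerate}
\item\label{BM1} The leaf through $b$ is algebraic.
\item\label{BM2} For any nef divisor $L$ on $B$, the closure of this leaf contains a rational curve $\Gamma$ through $b$ such that
\[
(L\cdot\Gamma)\leq 2r\,\frac{\deg f^*L}{\deg f^*\sG}.
\]
\end{enumerate}
\end{thm}

\begin{corollary}\label{algcor}
If $0<j<n$ is a break and $\mu_j>0$, then $\sF_j$ is an algebraic foliation.
\end{corollary}

\begin{proof}
The Lie bracket induces a linear map $\bigwedge^2\sF_j\to T_X/\sF_j$, which vanishes because $2\mu_j>\mu_{j+1}$. Now apply Theorem \ref{BMthm} \eqref{BM1} to a general curve, viewed in a resolution of $X$.
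\end{proof}

\begin{proposition}[{\cite[\S 3]{AD}, \cite[\S 3]{druel}}]\label{leafprop}
Let $\sF$ be an algebraic foliation on $X$ such that $K_\sF$ is $\Q$-Cartier. There are normal projective varieties $U$ and $T$, a birational morphism $\nu\colon U\to X$ and a surjective morphism $U\to T$ whose general fiber $Z$ has the following properties.
\begin{enumerate}
\item The map $\nu|_Z$ is the normalization of the closure of a leaf.
\item There is an effective $\Q$-divisor $\Delta$ on $Z$ such that $K_Z+\Delta\sim_\Q\nu^*K_\sF|_Z$. Its support is contained in the union of the $\nu$-exceptional divisors.
\end{enumerate}
\end{proposition}

We call $Z$ a \emph{general leaf} of $\sF$. Note that $H|_Z$ is an ample Cartier divisor.

\section{Terminal Fano varieties}\label{fano_section}

Throughout this section, $X$ is a terminal log Fano variety of dimension $n\geq 2$ such that $H:=-aK_X$ is Cartier. Slopes are taken with respect to $H$, so that $t_0=1/a$.

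\subsection{Admissible varieties}\label{adm_section}

We use the assumption on the Picard number only through the following condition.

\begin{definition}\label{admdfn}
We say that $X$ is \emph{admissible} if, for every break $j$, the class $c_1(\sF_j)$ is $\Q$-Cartier and numerically a multiple of $H$. In this case $c_1(T_X/\sF_j)\equiv t_jH$.
\end{definition}

\begin{lemma}\label{admlem}
A $\Q$-Fano variety is admissible. So is the geometric generic fiber of a Mori fiber space.
\end{lemma}

\begin{proof}
The first assertion is clear. The generic fiber $Y_\eta$ of a Mori fiber space is $\Q$-factorial and has Picard number one over the function field of the base. The geometric generic fiber is a terminal log Fano variety. The Harder--Narasimhan filtration of its tangent sheaf is unique, hence Galois invariant, and so it descends to $Y_\eta$. This gives the second assertion.
\end{proof}

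\subsection{Local properties}\label{local_section}

We fix an algebraic foliation $\sF$ of rank $j$ on $X$, where $0<j<n$. We assume that $K_\sF$ is $\Q$-Cartier and that
\[
K_\sF-K_X\equiv tH
\]
for some $t\in\Q$. Let $\nu\colon U\to X$, $Z$ and $\Delta$ be as in Proposition \ref{leafprop}. Write $K_U=\nu^*K_X+R_U$. Since $X$ is terminal and $aK_X$ is Cartier, every $\nu$-exceptional divisor appears in $R_U$ with coefficient at least $1/a$. Set
\[
R:=R_U|_Z,\qquad N:=R+\Delta.
\]
Since $K_U|_Z=K_Z$, the effective divisor $N$ is $\Q$-Cartier, and
\begin{equation}\label{Neq}
N\equiv tH|_Z,\qquad \Supp N=\Supp R.
\end{equation}

\begin{lemma}\label{basiclem}
We have $t\,(H^j\cdot Z)\geq 1/a$. In particular, $N$ is ample.
\end{lemma}

\begin{proof}
If $R\neq 0$, then $t(H^j\cdot Z)=(N\cdot H^{j-1})\geq(R\cdot H^{j-1})\geq 1/a$, because each component of $R$ has a positive integral degree.

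Suppose that $R=0$. Then $N=0$ and $t=0$ by \eqref{Neq}. Thus $\det(T_X/\sF)$ is numerically trivial, and hence torsion since $X$ is log Fano. Its dual is a subsheaf of the sheaf of reflexive $(n-j)$-forms. The associated cyclic cover of $X$, which is \'etale in codimension one, therefore carries a nonzero reflexive $(n-j)$-form. This cover is a log Fano variety, so it is rationally connected \cite{zhang}. A rationally connected log-terminal projective variety has no such form by \cite[Theorem 5.1]{GKKP}, a contradiction.
\end{proof}

The next proposition is the main use of the terminal condition.

\begin{proposition}\label{keyprop}
Assume that $j\geq 2$. Let $P\subset Z$ be a prime divisor which is not contained in $\Supp N$. Then
\[
t\,(H^{j-1}\cdot P)\geq\frac{1}{a}.
\]
\end{proposition}

\begin{proof}
Choose $m$ such that $mH|_Z$ is very ample. Let $S\subset Z$ be the intersection of $j-2$ general members of its linear system, with $S=Z$ if $j=2$. Then $S$ is a normal surface, and $D:=P\cap S$ is a reduced curve having no component in $\Supp N$.

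Since $N$ is ample, $P\cap\Supp N$ is nonempty of dimension $j-2$. Its degree with respect to $H$ is a positive integer. Hence $D$ meets $\Supp N$ in at least $m^{j-2}$ distinct points. Let $f\colon S'\to S$ be the minimal resolution.

\begin{claim}\label{keyclaim}
Every component of $f^{-1}(\Supp N|_S)$ has coefficient at least $1/a$ in $f^*(N|_S)$.
\end{claim}

To prove the claim, take a resolution $U''\to U$ such that the exceptional locus of $U''\to X$ is a divisor, and write $K_{U''}=K_X+R''$. Since $X$ is terminal, $\Supp R''$ is the whole exceptional locus, and all the coefficients of $R''$ are at least $1/a$. Let $Z''\subset U''$ be the fiber corresponding to $Z$, and let $S''\subset Z''$ be the inverse image of $S$. By Bertini's theorem, $S''\to S$ is a resolution, so it factors through $S'$. By adjunction,
\[
K_{S''}=M+R''|_{S''},\qquad M:=(K_X+(j-2)mH)|_S.
\]
Here $M$ is a $\Q$-Cartier divisor on $S$. Pushing forward to $S'$, we obtain
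\[
K_{S'}=f^*M+G,\qquad f_*G=R|_S,
\]
where $G$ is effective and $aG$ is integral.

The strict transform on $S''$ of an $f$-exceptional curve is contracted in $X$, so it lies in $\Supp R''$. Thus every $f$-exceptional curve is a component of $G$. By \eqref{Neq}, it follows that every component of $f^{-1}(\Supp N|_S)$ has coefficient at least $1/a$ in $G$.

Since $f$ is the minimal resolution, $K_{S'}$ is $f$-nef, and hence so is $G-f^*(N|_S)$. The pushforward of $f^*(N|_S)-G$ is the effective divisor $\Delta|_S$. By the negativity lemma \cite[Lemma 3.39]{KoMo}, we get $f^*(N|_S)\geq G$. This proves the claim.

Let $D'\subset S'$ be the strict transform of $D$. It has no component in $f^{-1}(\Supp N|_S)$, and it meets this set in at least $m^{j-2}$ points. Since $S'$ is nonsingular, Claim \ref{keyclaim} gives
\[
m^{j-2}\,t\,(H^{j-1}\cdot P)=(N\cdot D)=(f^*(N|_S)\cdot D')\geq\frac{m^{j-2}}{a}.\qedhere
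\]
\end{proof}

\subsection{Degrees of leaves}\label{degree_section}

For the rest of Section \ref{fano_section}, we assume that $X$ is admissible.

\begin{lemma}\label{poslem}
We have $\mu_n>0$. Consequently, $\sF_j$ is an algebraic foliation for every break $j>0$.
\end{lemma}

\begin{proof}
We have $\mu_1>0$ because $t_0>0$. Suppose that $\mu_n\leq 0$, and let $j$ be the largest integer with $\mu_j>0$. Then $j$ is a break with $0<j<n$ and $t_j\leq 0$. This contradicts Corollary \ref{algcor} and Lemma \ref{basiclem}.
\end{proof}

For a break $j>0$, let $Z_j$ be a general leaf of $\sF_j$, and set
\[
V_j:=(H^j\cdot Z_j),\qquad \Pi_j:=\frac{1}{\mu_1\cdots\mu_j}.
\]
Thus $Z_n=X$ and $V_n=(H^n)$. We also set $\Pi_0:=1$.

The closures of the general leaves of $\sF_j$ are parametrized by a subvariety of the Hilbert scheme of $X$. Let $B_j$ be a projective resolution of its closure, and let $p\colon\sU\to B_j$ be the induced flat family. The scheme $\sU\subset X\times B_j$ is integral, and $\sU\to X$ is birational. Let $X^\circ\subset X$ be a nonsingular open subset with complement of codimension at least two, over which $\sU\to X$ is an isomorphism and all the terms of the filtration are subbundles. Then $p$ gives a flat morphism $\pi\colon X^\circ\to B_j$.

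We define a divisor class on $B_j$ by $L_j:=p_*(H^{j+1})$. By flatness, every curve $\Gamma\subset B_j$ satisfies
\begin{equation}\label{Leq}
(L_j\cdot\Gamma)=(H^{j+1}\cdot p^{-1}(\Gamma)).
\end{equation}
In particular, $L_j$ is nef. If $j=n$, then $B_j$ is a point and $L_j=0$.

The following proposition is a relative version of the jet estimate in \cite[\S 3]{BY}, which is the case $j=n$.

\begin{proposition}\label{jetprop}
Let $j>0$ be a break, and let $C\subset X^\circ$ be a general curve.
\begin{enumerate}
\item\label{jet1} $V_j\leq e\,\Pi_j$, where $e=2.718\ldots$.
\item\label{jet2} $(\pi^*L_j\cdot C)\leq(j+1)V_j\,(H\cdot C)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $m\gg 0$, the sheaf $\sV_m:=p_*\sO_\sU(mH)$ is locally free, commutes with base change, and is a quotient of $H^0(X,mH)\otimes\sO_{B_j}$. Let $r_m$ be its rank. By the asymptotic Riemann--Roch formula on a fiber of $p$ and on $\sU\times_{B_j}C$, we have
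\[
r_m=\frac{V_j}{j!}m^j+O(m^{j-1}),\qquad
\deg\pi^*\sV_m|_C=\frac{(\pi^*L_j\cdot C)}{(j+1)!}m^{j+1}+O(m^j).
\]

Let $J^k$ be the bundle on $X^\circ$ of $k$-jets of sections of $\sO_X(mH)$ along $\sF_j$. It has a filtration with quotients $\Sym^l\sF_j^*\otimes\sO_X(mH)$ for $0\leq l\leq k$. Consider the evaluation map
\[
H^0(X,mH)\otimes\sO_{X^\circ}\to J^k.
\]
At a general point, it kills the sections vanishing on the leaf through that point. Since $J^k$ is locally free, the map factors through $\pi^*\sV_m$. The closure of a general leaf is integral, so $\pi^*\sV_m\to J^k$ is injective at the generic point of $C$ for $k\gg 0$. Hence $\pi^*\sV_m|_C$ has a filtration whose $l$-th quotient is a subsheaf of $\Sym^l\sF_j^*\otimes\sO_X(mH)|_C$.

The Harder--Narasimhan slopes of the last bundle are the numbers
\[
\Bigl(m-\sum_{i=1}^j\alpha_i\mu_i\Bigr)(H\cdot C),\qquad
\alpha\in\Z_{\geq 0}^j,\quad \sum_{i=1}^j\alpha_i=l.
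\]
The degree of a subsheaf of rank $r$ is at most the sum of the $r$ largest of them. Let $w(r)$ be the sum of the $r$ smallest values of $\sum\alpha_i\mu_i$, counted with multiplicity, as $\alpha$ runs over all of $\Z_{\geq 0}^j$. Summing over $l$, we get
\begin{equation}\label{degeq}
\deg\pi^*\sV_m|_C\leq\bigl(mr_m-w(r_m)\bigr)(H\cdot C).
\end{equation}

The simplex $\{\alpha\geq 0\mid\sum\alpha_i\mu_i\leq\rho\}$ has volume $\Pi_j\rho^j/j!$, and the average of $\sum\alpha_i\mu_i$ on it is $j\rho/(j+1)$. Therefore
\[
\lim_{m\to\infty}\frac{w(r_m)}{mr_m}=\frac{j}{j+1}\Bigl(\frac{V_j}{\Pi_j}\Bigr)^{1/j}.
\]
Dividing \eqref{degeq} by $mr_m(H\cdot C)$ and letting $m\to\infty$, we obtain
\[
0\leq\frac{(\pi^*L_j\cdot C)}{(j+1)V_j\,(H\cdot C)}
\leq 1-\frac{j}{j+1}\Bigl(\frac{V_j}{\Pi_j}\Bigr)^{1/j}.
\]
Both assertions follow, since $(1+1/j)^j<e$.
\end{proof}

We now combine this with Proposition \ref{keyprop}.

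\begin{proposition}\label{tailprop}
Let $0<j<n$ be a break.
\begin{enumerate}
\item\label{tail0} We have $1/t_j\leq aV_j$.
\item\label{tail1} If $i:=j-1$ is a positive break, then $1/t_j\leq aV_i$.
\item\label{tail2} If $i:=j-2$ is a positive break, then $1/t_j\leq 2(i+1)aV_i/\mu_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
\eqref{tail0} This is Lemma \ref{basiclem}.

\eqref{tail1} The leaf of $\sF_i$ through a general point of $Z_j$ defines a prime divisor $P\subset Z_j$ of degree $V_i$, which is not contained in $\Supp N$. Apply Proposition \ref{keyprop} to $P$.

\eqref{tail2} Let $p\colon\sU\to B_i$ and $\pi\colon X^\circ\to B_i$ be the morphisms attached to $\sF_i$. Since $\sF_i\subset\sF_j$, the map $X\dashrightarrow B_j$ factors through a rational map $B_i\dashrightarrow B_j$. Its fibers define a foliation $\sG$ of rank two on $B_i$.

The sheaf $\sG$ is a subbundle of $T_{B_i}$ outside a subset of codimension at least two. Since $\pi$ is flat, the image of a general curve $C$ avoids this subset. The differential of $\pi$ induces a map
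\[
(\sF_j/\sF_i)|_C\to\pi^*\sG|_C,
\]
which is generically an isomorphism. The source is ample of degree at least $2\mu_j(H\cdot C)$, so the same is true of the target.

Take a general point $x\in C$. By Theorem \ref{BMthm} \eqref{BM2} and Proposition \ref{jetprop} \eqref{jet2}, the closure of the leaf of $\sG$ through $\pi(x)$ contains a curve $\Gamma\ni\pi(x)$ such that
\[
(L_i\cdot\Gamma)\leq 4\cdot\frac{(i+1)V_i\,(H\cdot C)}{2\mu_j(H\cdot C)}=\frac{2(i+1)V_i}{\mu_j}.
\]
Choose a component of $p^{-1}(\Gamma)$ passing through $x$. It has dimension $i+1=j-1$. Since $\sU\to X$ is an isomorphism near $x$, this component maps birationally onto a divisor in the closure of the leaf of $\sF_j$ through $x$. Let $P\subset Z_j$ be the strict transform of this divisor on the normalization. As $x$ is general, $P$ is not contained in $\Supp N$. By \eqref{Leq}, we have $(H^{j-1}\cdot P)\leq(L_i\cdot\Gamma)$. Now apply Proposition \ref{keyprop}.
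\end{proof}

\section{Examples}\label{ex_section}

We describe the weighted projective spaces mentioned in Section \ref{intro_section}. They show the role of each assumption on the singularities in Theorem \ref{mainthm}.

\begin{example}[{\cite{nill}}]\label{nillex}
Let $n\geq 3$ and $h:=2(s_{n-1}-1)$. The variety
\[
X=\pr(h/s_0,\dots,h/s_{n-2},1,1)
\]
is Gorenstein and canonical, with $-K_X=\sO(h)$ and volume $2(s_{n-1}-1)^2$. Thus Theorem \ref{mainthm} fails for canonical singularities.

The failure is already visible in Proposition \ref{keyprop}. For $0<j<n$, consider the foliation of rank $j$ given by the projection to the last $n+1-j$ coordinates. Its general leaf is $\pr(h/s_0,\dots,h/s_{j-1},1)$, which has degree $s_j-1$, and we have $t=1/(s_j-1)$. Hence the inequality of Lemma \ref{basiclem} holds with equality. For $j\geq 2$, however, a leaf $P$ of the previous foliation satisfies $t(H^{j-1}\cdot P)=1/s_{j-1}<1$.
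\end{example}

\begin{example}[{\cite[Lemma 3.7]{kasprzyk}}]\label{kasex}
Let $h:=s_{n-1}-1$. The variety $\pr(h/s_0,\dots,h/s_{n-2},1,1)$ is a $\Q$-Fano variety of volume
\[
\frac{s_{n-1}^n}{(s_{n-1}-1)^{n-2}}>2^{2^{n-1}}.
\]
Thus no bound of the form $\exp(c\varphi^n)$, with an absolute constant $c$, holds for the volumes of all $\Q$-Fano varieties.
\end{example}

\begin{example}[{\cite[\S 4]{wang}}]\label{wangex}
For each $n=2k+1\geq 5$, there is a Gorenstein terminal weighted projective space of dimension $n$ and volume $2^{k+1}(s_k-1)^4$. The first two are $\pr(4,3,2,1,1,1)$ and $\pr(28,21,14,12,6,1,1,1)$. Hence $\varphi$ cannot be replaced in Theorem \ref{mainthm} by a number smaller than $\sqrt{2}$.
\end{example}

\section{Proof of Theorem \ref{mainthm}}\label{proof_section}

The case $n=1$ is trivial, so let $n\geq 2$. A general fiber of a Mori fiber space has the same volume as the geometric generic fiber. By Lemma \ref{admlem}, we may therefore assume that $X$ is admissible. We keep the notation of Section \ref{fano_section}.

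For a break $j$, set
\[
x_j:=\log(ea\Pi_j),\qquad
y_j:=\begin{cases}\log(1/t_j)&(j<n),\\ 0&(j=n),\end{cases}
\qquad \Phi_j:=x_j+\varphi^{-1}y_j.
\]
We have $x_0=1+\log a$ and $y_0=\log a$. Since the slopes are positive and add up to $1/a$, Propositions \ref{jetprop} \eqref{jet1} and \ref{tailprop} \eqref{tail0} give
\begin{equation}\label{xyeq}
0\leq y_j\leq x_j\quad\text{for all breaks }j,\qquad
\log(aV_j)\leq x_j\quad\text{if }j>0.
\end{equation}
It is enough to prove that $\Phi_n\leq 2\varphi^n\log(100a)$.

\subsection{Choice of the breaks}\label{proof1_section}

\begin{lemma}\label{steplem}
For any break $i<n$, there is a break $j=i+k$ with $k\geq 1$ such that $\mu_j\geq t_i/(k(k+1))$.
\end{lemma}

\begin{proof}
Since $\sum_{l\geq 1}1/(l(l+1))=1$, there is an integer $1\leq l\leq n-i$ such that $\mu_{i+l}\geq t_i/(l(l+1))$. Let $j=i+k$ be the smallest break with $j\geq i+l$. Then $\mu_j=\mu_{i+l}$ and $k\geq l$.
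\end{proof}

Starting from $0$ and applying Lemma \ref{steplem} repeatedly, we obtain a sequence of breaks ending at $n$. Fix two consecutive members $i$ and $j=i+k$ of this sequence, and set $c_k:=\log(k(k+1))$. Then
\begin{equation}\label{stepeq}
\log(1/\mu_j)\leq y_i+c_k,\qquad x_j\leq x_i+k(y_i+c_k).
\end{equation}
In the next three subsections, we assume that $i\geq 1$ and prove
\begin{equation}\label{goaleq}
\varphi^{-k}\Phi_j\leq\Phi_i+3+\frac{i}{4}.
\end{equation}
We use the identities $1+\varphi^{-1}=\varphi$ and $2+\varphi^{-1}=1+\varphi=\varphi^2$. The upper bounds for $y_j$ below are nonnegative, so they also hold when $j=n$.

\subsection{The case $k=1$}\label{proof2_section}

By Proposition \ref{tailprop} \eqref{tail1} and \eqref{xyeq}, we have $y_j\leq x_i$. Together with \eqref{stepeq}, this gives
\[
\Phi_j\leq x_i+y_i+\log 2+\varphi^{-1}x_i=\varphi\,\Phi_i+\log 2.
\]
Thus \eqref{goaleq} holds.

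\subsection{The case $k=2$}\label{proof3_section}

By Proposition \ref{tailprop} \eqref{tail2}, \eqref{xyeq} and \eqref{stepeq}, we have
\[
x_j\leq x_i+2y_i+2\log 6,\qquad y_j\leq x_i+y_i+\log 6+\log(2i+2).
\]
Hence
\[
\Phi_j\leq\varphi x_i+\varphi^2y_i+\varphi^2\log 6+\varphi^{-1}\log(2i+2).
\]
Since $y_i\leq x_i$, we have $\varphi x_i+\varphi^2y_i\leq\varphi^2x_i+\varphi y_i=\varphi^2\Phi_i$. Moreover, $\varphi^{-3}<1/4$ and $\log(2i+2)\leq\log 2+i$. Therefore
\[
\varphi^{-2}\Phi_j\leq\Phi_i+\log 6+\frac{\log 2+i}{4},
\]
which implies \eqref{goaleq}.

\subsection{The case $k\geq 3$}\label{proof4_section}

Here we use only $y_j\leq x_j$. By \eqref{stepeq},
\[
\Phi_j\leq\varphi x_j\leq\varphi(x_i+ky_i)+\varphi kc_k.
\]
The inequality $\varphi(x+ky)\leq\varphi^k(x+\varphi^{-1}y)$ holds whenever $0\leq y\leq x$. Indeed, it is linear in $y$, it is clear for $y=0$, and for $y=x$ it follows from $k+1\leq\varphi^k$, which holds for $k\geq 3$. Thus
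\[
\varphi^{-k}\Phi_j\leq\Phi_i+\varphi^{1-k}kc_k.
\]
The sequence $\varphi^{1-k}kc_k$ is decreasing for $k\geq 3$, and its value at $k=3$ is $2.84\ldots$. This proves \eqref{goaleq}.

\subsection{Conclusion}\label{proof5_section}

It remains to consider the first step, where $i=0$ and $j=k$. By \eqref{xyeq} and \eqref{stepeq},
\[
\varphi^{-k}\Phi_k\leq\varphi^{1-k}x_k\leq\varphi^{1-k}(k+1)\log a+\varphi^{1-k}(1+kc_k).
\]
The coefficient of $\log a$ takes its maximum $2$ at $k=1$. The last term takes its maximum $3.22\ldots$ at $k=3$. Hence $\varphi^{-k}\Phi_k\leq 2\log a+3.23$.

For each later step, \eqref{goaleq} says that
\[
\varphi^{-j}\Phi_j\leq\varphi^{-i}\Phi_i+\Bigl(3+\frac{i}{4}\Bigr)\varphi^{-i}.
\]
The values of $i$ in these steps are distinct positive integers, and
\[
\sum_{i\geq 1}\Bigl(3+\frac{i}{4}\Bigr)\varphi^{-i}=3\varphi+\frac{\varphi^3}{4}<5.92.
\]
Consequently,
\[
\varphi^{-n}\Phi_n\leq 2\log a+9.15<2\log(100a).
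\]
Since $\log(H^n)\leq x_n=\Phi_n$, Theorem \ref{mainthm} follows. \qed

\begin{proof}[Proof of Corollary \ref{maincor}]
\eqref{maincor1} A Gorenstein log Fano variety is canonical. If it has no crepant exceptional divisor, then it is terminal, and Theorem \ref{mainthm} applies with $a=1$. The comparison for $n\geq 15$ follows from $s_{n-1}-1\geq 1806^{2^{n-5}}$.

\eqref{maincor2} Set $H:=-aK_X$. Then $(A\cdot H^{n-1})=(H^n)/(aq)$ is a positive integer, so $aq\leq(H^n)$.

\eqref{maincor3} The morphism is flat over a point of codimension one. Thus the fiber over this point has the same degree with respect to $-aK_Y$ as a general fiber. Each of its components has a positive integral degree, so Theorem \ref{mainthm} gives the assertion.
\end{proof}

\end{document}
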